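\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\GK}{\mathscr{G}_K}
\newcommand{\Fb}{\breve F}
\newcommand{\bD}{\mathbf D}
\newcommand{\sol}{\otimes^{\blacksquare}}
\newcommand{\eps}{\otimes^{\varepsilon}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pet}{\textup{pro\'et}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
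\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\uHom}{\underline{\Hom}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{On the mysterious functor for rigid-analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct functors that recover the filtered de Rham complex of any smooth rigid-analytic variety over a $p$-adic field from its $p$-adic pro-\'etale cohomology, regarded as a complex of $v$-sheaves on the base. In the partially proper case we also recover the Hyodo--Kato cohomology groups. No support condition and no finiteness hypothesis is needed. This gives a corrected, covariant form of the \'etale-to-de Rham direction of the $C_{\st}$ conjecture of Colmez--Nizio{\l}. The functors are those of Fontaine, with the tensor product replaced by a product that satisfies the projection formula on every variety. As an application, smooth affinoid and Stein spaces are determined by their cohomology rings.
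\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Throughout, $K$ is a finite extension of $\Qp$, and $C$ is the completion of an algebraic closure of $K$. We write $\GK$ for the absolute Galois group of $K$, $I_K$ for its inertia subgroup, and $\Fb\subset C$ for the completed maximal unramified extension of $\Qp$.

\subsection{History and motivation}
Grothendieck asked for a ``mysterious functor'' that produces the de Rham and crystalline cohomology of a variety out of its $p$-adic \'etale cohomology. For algebraic varieties, the answer is given by Fontaine's functors $V\mapsto (V\otimes B_{\dR})^{\GK}$ and $D_{\mathrm{pst}}$, \cite{Fo1}. The same functors work for smooth proper rigid-analytic varieties, \cite{Sch1}, \cite{CN2}.

Without properness the problem changes, because the pro-\'etale cohomology contains large spaces of differential forms, \cite{CDN}. Colmez--Nizio{\l} conjectured that, for every smooth dagger variety $X$ over $K$, one still has
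\begin{equation}\label{naive}
H^i_{\dR}(X)^*\cong \Hom_{\GK}(H^i_{\pet}(X_C,\Qp),B_{\dR}),
\end{equation}
together with a similar formula for the Hyodo--Kato cohomology, \cite[Conjecture 1.6]{CN2}. This is the \'etale-to-de Rham direction of their $C_{\st}$ conjecture. They proved it for proper varieties, Stein spaces and analytifications, among others. Recently, Colmez--Nizio{\l}--Shao showed that the $C_{\st}$ conjecture fails for a family of elliptic curves over an open disk, and concluded that (\ref{naive}) has to be replaced by a derived statement, \cite{CNS}.

For cohomology with compact support, a derived statement was proposed in \cite{Gi}, \cite{CGN}, and proved by Colmez--Gilles--Li--Nizio{\l}, \cite{CGLN}. They regard the compactly supported cohomology of a smooth partially proper variety as a functor on perfectoid spaces, and they take derived homomorphisms from it into period sheaves. This recovers the filtered de Rham complex. It also recovers the Hyodo--Kato cohomology, provided that the latter is finite-dimensional.

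For the usual cohomology, the problem of finding such a functor remained open. The method of \emph{loc.\ cit.} applies to quasi-compact dagger varieties, but not to general partially proper ones, since it would require control of the derived duals of Fr\'echet spaces. See \cite[\S 1.1.2]{CGLN} and the introduction of \cite{CNS}.

\subsection{Main results}
We solve this problem by mapping period sheaves \emph{into} the cohomology.

Given a rigid-analytic variety $f:X\to\Spa K$ and a $\Qp$-local system $\Ll$ on $X$, put
$$\Hh(X,\Ll):=Rf_*\Ll\in D(K_v),$$
where $D(K_v)$ is the derived category of $v$-sheaves of $\Qp$-vector spaces on $\Spa K$. Its value on $\Spa C$ is $R\Gamma_{\pet}(X_C,\Ll)$. Let $\Log_m$ be the representation of $\GK$ on the polynomials of degree $\le m$ in $\log t$. For $M\in D(K_v)$ and $a\in\Zz$, we define a complex of condensed $K$-vector spaces by
\begin{equation}\label{defD}
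\Fil^a\bD_{\dR}(M):=\colim_m R\uHom_{K_v}\bigl(\Bb_{\dR}/\Fil^{-a}\Bb_{\dR},\;M\otimes\Log_m\bigr)[1].
\end{equation}

\begin{theorem}[\S\ref{proofA}]\label{A}
Let $X$ be any smooth rigid-analytic variety over $K$. Let $\Ll$ be a de Rham $\Qp$-local system on $X$, with associated filtered connection $\cE$. There are natural isomorphisms of complexes of solid $K$-vector spaces
$$\Fil^a\bD_{\dR}(\Hh(X,\Ll))\simeq \Fil^aR\Gamma_{\dR}(X,\cE),\qquad a\in\Zz,$$
compatible with the change of $a$. In particular, $\Fil^0\bD_{\dR}(\Hh(X,\Qp))\simeq R\Gamma_{\dR}(X)$.
\end{theorem}

In Definition \ref{defst} we construct functors $\bD^i_{\st}$, for $i\in\Zz$, from $D(K_v)$ to solid $\Fb$-vector spaces with actions of $\varphi$, $N$ and $\GK$.

\begin{theorem}[\S\ref{proofB}]\label{B}
Let $X$ be a connected, paracompact, partially proper, smooth rigid-analytic variety over $K$. For all $i\ge0$, there is a natural isomorphism of Fr\'echet spaces
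$$\bD^i_{\st}(\Hh(X,\Qp))\cong H^i_{\HK}(X_C)$$
that commutes with $\varphi$, $N$ and $\GK$.
\end{theorem}

The groups in Theorem \ref{B} may have infinite dimension, as they do for the Drinfeld spaces and their coverings. The inertia group need not act on them through a finite quotient.

Taking the cup product into account, one can recover the variety itself. A conditional reconstruction of the de Rham algebra, from the cohomology with compact support, is given in \cite{CGLN}.

\begin{theorem}[\S\ref{appli}]\label{C}
Let $X$ and $X'$ be smooth quasi-Stein spaces over $K$, for instance affinoid or Stein spaces. Suppose that there is an isomorphism $\Hh(X,\Qp)\simeq\Hh(X',\Qp)$ in $D(K_v)$ that respects the units and the cup products. Then $X\cong X'$.
\end{theorem}

\begin{rem} We make the scope of these results precise.
\begin{enumerate}[(i)]
\item Our functors are covariant, like Fontaine's. We do not prove the contravariant formula, with $R\Hom(\Hh(X,\Qp),-)$, envisaged in \cite{CGLN} and \cite{CNS}. Theorems \ref{A} and \ref{B} replace it.
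\item As in \cite{CGLN}, the input is the cohomology over a varying perfectoid base, and not only its value on $C$. The appendix of \emph{loc.\ cit.} shows that solid $\GK$-modules have the wrong $\Ext$ groups for such formulas.
\item Theorem \ref{B} is a statement about cohomology groups. This is necessary: $D_{\mathrm{pst}}$ has no triangulated extension to $D(K_v)$ with values in complexes of ordinary $(\varphi,N,\GK)$-modules (Proposition \ref{nogo}).
\end{enumerate}
\end{rem}

\subsection{Overview of the strategy}
The cohomology of the period sheaves on a non-proper variety has been compared with the de Rham and Hyodo--Kato cohomologies by Bosco, \cite{Bo1}, \cite{Bo2}. What is missing is a way to obtain it from the cohomology of $\Qp$. For proper varieties this is done by the primitive comparison theorem, which is a projection formula. That formula is false already for the affine line.

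We keep the formula and change the tensor product. For $V\in D(K_v)$, let $V^\vee:=R\sHom(V,\Qp)$. In analogy with Schwartz's $\varepsilon$-product of locally convex spaces, set
$$M\eps V:=R\sHom(V^\vee,M).$$
This is a right adjoint in $M$, so it commutes with direct images. If $V$ is reflexive, we obtain
$$\Hh(X,\Ll)\eps V\simeq Rf_*(\Ll\otimes V)$$
for every $X$. The $\Ext$ computations of Le Bras and Ansch\"utz--Le Bras, \cite{LB}, \cite{ALB}, show that Banach--Colmez spaces are reflexive. These computations also underlie the duality theorems of \cite{ALBM} and \cite{LNRZ}. Here the only objects that we dualize are period sheaves, which explains why no finiteness condition on $X$ appears.

It remains to descend along $\GK$ in a way that survives the exhaustion of $X$ by quasi-compact subspaces. On the de Rham side we adjoin $\log t$, following \cite{Fo2} and \cite{CGN}. On the Hyodo--Kato side, the smooth vectors give in general only a dense subspace. We recover instead each isotypic component for Frobenius and inertia, and then take their product.

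\subsection{Leitfaden of the paper}
The projection formula is proved in \S\ref{epsilon}. We deduce Theorem \ref{A} in \S\ref{derham}, and Theorem \ref{B} in \S\ref{hyodo}. These two sections are independent of each other. Theorem \ref{C} is proved in \S\ref{appli}.

\subsection{Notation and conventions}\label{conv}
We work below a cut-off cardinal as in \cite[\S4]{Sch2}. Rigid-analytic varieties are quasi-separated. For $Y$ a rigid-analytic variety over $K$ or $C$, we let $Y_v$ be the site of perfectoid spaces over $Y$ with the $v$-topology, and $D(Y_v)$ the derived category of $\underline{\Qp}$-modules on it. We abbreviate $(\Spa K)_v$ and $(\Spa C)_v$ to $K_v$ and $C_v$. Tensor products of sheaves are derived. Local systems have finite rank, and need not contain a lattice.

Cohomology is always condensed: $R\Gamma(Y,M)$ sends an extremally disconnected set $\Sigma$ to the cohomology of $M$ on $Y\times\Sigma$. We set $R\uHom_{Y_v}:=R\Gamma(Y,R\sHom)$. Fr\'echet spaces over $\Qp$, $K$ or $\Fb$ are viewed as solid vector spaces. We use the following facts from the theory of Clausen--Scholze, proved in \cite[Appendix A]{Bo1}.
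\begin{enumerate}[(F1)]
\item An exact sequence of Fr\'echet spaces is exact as a sequence of solid vector spaces.
\item Fr\'echet spaces are flat for the solid tensor product $\sol$. On Fr\'echet spaces, $\sol$ agrees with $\widehat\otimes$ and commutes with countable products.
\end{enumerate}

We denote by $\Oh$, $\Bb_{\dR}^+$, $\Bb_{\dR}$, $\Bb$ and $\Bb_e=\Bb[1/t]^{\varphi=1}$ the usual period sheaves, \cite[\S4]{Bo1}. Thus $\Bb(S)$ is the ring of functions on the covering $Y_S$ of the Fargues--Fontaine curve $\mathrm{FF}_S=Y_S/\varphi^{\Zz}$. We write $B=\Bb(C)$ and $\Fil^a=\Fil^a\Bb_{\dR}$. The sheaves $\Oh$, $\Fil^a$ and $\Bb$ are acyclic on affinoid perfectoid spaces, for both the pro-\'etale topology and the $v$-topology. Hence their cohomology, also after a twist by a local system, may be computed in either topology.

\section{\textbf{The $\varepsilon$-product}}\label{epsilon}

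The purpose of this section is to prove the projection formula.

\subsection{Reflexive complexes}
The fundamental exact sequence $0\to\Qp\to\Bb_e\to\Bb_{\dR}/\Bb_{\dR}^+\to0$, \cite[Corollary 4.18]{Bo1}, defines a morphism
$$\delta:\Bb_{\dR}/\Bb_{\dR}^+\to\Qp[1]$$
in $D(K_v)$. Restricting it to $\gr^{-1}\Bb_{\dR}=\Oh(-1)$ and twisting, we get the class $\delta_0:\Oh\to\Qp(1)[1]$ of the extension $0\to\Qp(1)\to\Bb^{\varphi=p}\to\Oh\to0$. Its pushout along $\Qp(1)\to\Oh(1)$ is the class $e\in\Ext^1(\Oh,\Oh(1))$ of $\Bb_{\dR}^+/\Fil^2$.

\begin{theorem}[{Ansch\"utz--Le Bras, \cite[Theorem 3.8]{ALB}}]\label{ALB} The following hold on $K_v$.
\begin{enumerate}[(i)]
\item The pairing $\Oh\otimes\Oh\to\Oh\xrightarrow{\delta_0}\Qp(1)[1]$ induces an isomorphism $\Oh\simeq R\sHom(\Oh,\Qp(1))[1]$.
\item We have $\sHom(\Oh,\Oh)=\Oh$, and $\sExt^1(\Oh,\Oh(1))$ is the free $\Oh$-module on $e$.
\end{enumerate}
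\end{theorem}

\begin{df}
Let $M$ and $V$ be objects of $D(K_v)$, or of $D(C_v)$. We put
$$V^\vee:=R\sHom(V,\Qp),\qquad M\eps V:=R\sHom(V^\vee,M).$$
We say that $V$ is \emph{reflexive} if the map $V\to V^{\vee\vee}$ is an isomorphism. We call $V$ a \emph{Banach--Colmez complex} if its restriction to $C_v$ lies in the thick subcategory generated by $\Qp$ and $\Oh$.
\end{df}

\begin{lemma}\label{refl}\
\begin{enumerate}[(i)]
\item Banach--Colmez complexes are reflexive.
\item For a finite-dimensional isocrystal $D$ over $\Fb$, the complex $[D\otimes_{\Fb}\Bb\xrightarrow{\varphi-1}D\otimes_{\Fb}\Bb]$ on $C_v$ is a Banach--Colmez complex.
\end{enumerate}
\end{lemma}
\begin{proof}
Reflexivity can be checked on $C_v$, and the reflexive objects form a thick subcategory containing $\Qp$. The pairing of Theorem \ref{ALB}(i) is symmetric, so it is perfect in both variables. Hence $\Oh$ is reflexive, which proves (i).

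For (ii), consider the triangulated functor that sends a perfect complex $\mathcal F$ on $\mathrm{FF}_C$ to the object $S\mapsto R\Gamma(\mathrm{FF}_S,\mathcal F)$ of $D(C_v)$, \cite[\S II.2]{FS}. It takes $\cO$ to $\Qp$, and the residue field of the point $\infty$ to $\Oh$. It takes the vector bundle attached to $D$ to the complex in the statement. Since $B_e=\Bb_e(C)$ is a principal ideal domain, \cite{FF}, this bundle is a modification at $\infty$ of a trivial bundle. It therefore lies in the triangulated subcategory generated by $\cO$ and the residue field of $\infty$.
\end{proof}

\subsection{The projection formula}
We use the same symbol for a complex on the base and for its restriction to a variety.

\begin{prop}\label{proj}
Let $f:X\to\Spa K$ be a rigid-analytic variety, and let $\Ll$ be a $\Qp$-local system on $X$. For $T\in D(K_v)$, there is a natural isomorphism
$$R\sHom(T,Rf_*\Ll)\simeq Rf_*(\Ll\otimes T^\vee).$$
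In particular, if $V$ is reflexive, then
$$\Hh(X,\Ll)\eps V\simeq Rf_*(\Ll\otimes V).$$
The same statements hold over $C$.
\end{prop}
\begin{proof}
By adjunction, $R\sHom(T,Rf_*\Ll)\simeq Rf_*R\sHom(T|_X,\Ll)$. The topos of $X_v$ is the slice of the topos of $K_v$ over the sheaf represented by $X$. Restriction to a slice commutes with $R\sHom$, so $R\sHom(T|_X,\Qp)=T^\vee|_X$. As $\Ll$ is locally free of finite rank, the map $\Ll\otimes T^\vee|_X\to R\sHom(T|_X,\Ll)$ is an isomorphism. This proves the first formula. The second one is the case $T=V^\vee$.
\end{proof}

The K\"unneth formula for the complexes $\Hh(X,\Ll)$ fails with the ordinary tensor product, even for proper curves, \cite[\S1.2]{LNRZ}. It holds with the $\varepsilon$-product.

\begin{cor}
Let $X$ and $Y$ be rigid-analytic varieties over $K$, with $Y$ proper. For $\Qp$-local systems $\Ll$ on $X$ and $\Ll'$ on $Y$, we have
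$$\Hh(X\times Y,\Ll\boxtimes\Ll')\simeq\Hh(X,\Ll)\eps\Hh(Y,\Ll').$$
\end{cor}
\begin{proof}
Direct images commute with restriction to a slice. Hence the direct image of $\Ll\boxtimes\Ll'$ on $X$ is $\Ll\otimes\Hh(Y,\Ll')$. By \cite[Theorem 1.1.2, \S1.2]{LNRZ}, $\Hh(Y,\Ll')$ is a Banach--Colmez complex. We conclude by Lemma \ref{refl} and Proposition \ref{proj}.
\end{proof}

\section{\textbf{The de Rham functor}}\label{derham}

Here we rewrite (\ref{defD}) in terms of the $\varepsilon$-product, and we prove Theorem \ref{A}.

\subsection{A predual of the de Rham period sheaf}
The products $\Fil^a\otimes(\Bb_{\dR}/\Fil^{-a})\to\Bb_{\dR}/\Bb_{\dR}^+$, followed by $\delta$, define pairings with values in $\Qp[1]$.

\begin{lemma}\label{predual}
For $a\le b$, these pairings induce isomorphisms
$$\Fil^a/\Fil^b\simeq(\Fil^{-b}/\Fil^{-a})^\vee[1],\qquad \Fil^a\simeq(\Bb_{\dR}/\Fil^{-a})^\vee[1].$$
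They are $\Bb_{\dR}^+$-linear, and compatible with the change of $a$ and $b$.
\end{lemma}
\begin{proof}
Choose an injective resolution $J$ of $\Qp$, and represent $\delta$ by a map of complexes $\Bb_{\dR}/\Bb_{\dR}^+\to J[1]$. The pairings then give compatible maps of complexes of $\Bb_{\dR}^+$-modules
$$\Fil^a/\Fil^b\to\sHom(\Fil^{-b}/\Fil^{-a},J)[1].$$
For $b=a+1$, this is the $a$-th Tate twist of the isomorphism in Theorem \ref{ALB}(i). Induction on $b-a$ gives the first assertion. For the second one, we pass to the derived limit over $b$. Indeed, $\Bb_{\dR}/\Fil^{-a}=\colim_b\Fil^{-b}/\Fil^{-a}$, and $\Fil^a=R\varprojlim_b\Fil^a/\Fil^b$, as one sees on affinoid perfectoid spaces.
\end{proof}

\begin{notation}
Let $\chi$ be the cyclotomic character, and put $Z:=\log\chi(\GK)\cong\Zz_p$. We let $\Log_m\subset\Qp[\ell]$ be the space of polynomials of degree $\le m$, on which $z\in Z$ acts by $\ell\mapsto\ell+z$. The variable $\ell$ stands for $\log t$. We regard $\Log_m$ as a representation of $\GK$, and hence as a local system on $K_v$.
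\end{notation}

The complex $R\Gamma(Z,\Log_m)$ is computed by $[\Log_m\xrightarrow{\gamma-1}\Log_m]$, for a topological generator $\gamma$ of $Z$. Thus it is a perfect complex over $\Qp$. Its $H^0$ is $\Qp$, and its $H^1$ is spanned by the class of $\ell^m$, which vanishes in $H^1(Z,\Log_{m+1})$. Therefore
\begin{equation}\label{logacyclic}
\colim_m R\Gamma(Z,\Log_m)\simeq\Qp.
\end{equation}

\begin{rem}
By Lemma \ref{refl} and Lemma \ref{predual}, for every $M\in D(K_v)$ we have
$$R\sHom(\Bb_{\dR}/\Fil^{-a},M)[1]\simeq R\varprojlim\nolimits_b\,M\eps(\Fil^a/\Fil^b).$$
Hence (\ref{defD}) is the functor $V\mapsto R\Gamma(\GK,V\otimes\Fil^aB_{\dR}[\log t])$, with $\otimes$ replaced by $\eps$.
\end{rem}

\subsection{The comparison with the de Rham complex}\label{proofA}
Let $X$, $\Ll$ and $\cE$ be as in Theorem \ref{A}. This means that $\Ll\otimes\Bb_{\dR}^+\cong\Fil^0(\cE\otimes\cO\Bb_{\dR})^{\nabla=0}$. Let $\DR(\cE)$ be the de Rham complex of $\cE$, filtered by $\Fil^a\DR(\cE)^j=\Fil^{a-j}\cE\otimes\Omega^j_X$. Its sections on an affinoid are Banach spaces, and we view it as a complex of sheaves of solid $K$-vector spaces. By definition, $\Fil^aR\Gamma_{\dR}(X,\cE)=R\Gamma(X,\Fil^a\DR(\cE))$.

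\begin{theorem}[{Bosco, \cite[Theorem 6.5(i), Corollary 6.12]{Bo1}}]\label{bosco1}
The Poincar\'e lemma induces natural $\GK$-equivariant isomorphisms, compatible with the change of $a$,
$$R\Gamma(X_C,\Ll\otimes\Fil^a)\simeq R\Gamma\bigl(X,\Fil^a(\DR(\cE)\sol_KB_{\dR})\bigr).$$
If $X$ is affinoid, the right-hand side is computed by the complex of global sections.
\end{theorem}

We also need Tate's theorem with Banach coefficients.

\begin{lemma}\label{tate}
Let $W$ be a $K$-Banach space with trivial $\GK$-action, and let $m\ge0$. The complex
$$R\Gamma(\GK,\,W\widehat\otimes_K\Fil^bB_{\dR}\otimes\Log_m)$$
vanishes for $b>0$. For $b\le0$, inflation identifies it with $W\otimes R\Gamma(Z,\Log_m)$.
\end{lemma}
\begin{proof}
Since $\Log_m$ is an iterated extension of trivial representations of $Z$, we may assume that $m=0$. Next, $W\widehat\otimes_K\Fil^bB_{\dR}$ is the derived limit of its quotients by the filtration. So it suffices to show that $R\Gamma(\GK,W\widehat\otimes_KC(j))$ vanishes for $j\ne0$, and equals $W\otimes R\Gamma(Z,\Qp)$ for $j=0$.

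Evaluating on an extremally disconnected set $\Sigma$ replaces $W$ by the Banach space $\mathscr C^0(\Sigma,W)$. We may thus work with ordinary continuous cochains, \cite[Appendix B]{Bo1}. For $W=K$, the claim is Tate's theorem, \cite[\S3]{Ta}. It states that a certain complex of $K$-Banach spaces is acyclic: the cochain complex if $j\ne0$, and the cone of inflation if $j=0$. The complex for general $W$ is obtained from it by applying the exact functor $W\widehat\otimes_K-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We apply Proposition \ref{proj} to the local system $\Ll\otimes\Log_m$ and to $T=(\Bb_{\dR}/\Fil^{-a})[-1]$. By Lemma \ref{predual}, we get
$$\Fil^a\bD_{\dR}(\Hh(X,\Ll))\simeq\colim_mA_m(X),\qquad A_m(X):=R\Gamma(X,\Ll\otimes\Fil^a\otimes\Log_m).$$
Descent along the $\GK$-torsor $X_C\to X$ and Theorem \ref{bosco1} give
$$A_m(X)\simeq R\Gamma\Bigl(\GK,\;R\Gamma\bigl(X,\Fil^a(\DR(\cE)\sol_KB_{\dR})\bigr)\otimes\Log_m\Bigr).$$
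Hence inflation and the inclusion $\Fil^a\DR(\cE)\subset\Fil^a(\DR(\cE)\sol_KB_{\dR})$ define a map
\begin{equation}\label{finitelevel}
\Fil^aR\Gamma_{\dR}(X,\cE)\otimes_{\Qp}R\Gamma(Z,\Log_m)\longrightarrow A_m(X),
\end{equation}
which is natural in $(X,\Ll)$, $a$ and $m$.

We claim that (\ref{finitelevel}) is an isomorphism for every $m$. Both sides take a hypercovering of $X$ by disjoint unions of affinoids to a derived limit. For the source, this uses that $R\Gamma(Z,\Log_m)$ is perfect. So we may assume that $X$ is affinoid, and we may treat each term of the de Rham complex separately. The filtration of $\cE$ is now finite, and it splits because its graded pieces are projective. Put $W_s:=(\gr^s\cE\otimes\Omega^j_X)(X)$. In degree $j$, the inclusion above becomes
$$\bigoplus_{s\ge a-j}W_s\subset\bigoplus_sW_s\widehat\otimes_K\Fil^{a-j-s}B_{\dR}.$$
The claim follows from Lemma \ref{tate}.

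Having proved the claim for all $X$, we take the colimit over $m$ in (\ref{finitelevel}), and conclude by (\ref{logacyclic}).
\end{proof}

\section{\textbf{The Hyodo--Kato functor}}\label{hyodo}

We now define the functors $\bD^i_{\st}$ and prove Theorem \ref{B}.

\subsection{Isotypic decompositions}
Let $\cS$ be the category of finite-dimensional isocrystals over $\Fb$ endowed with an action of $I_K$ through a finite quotient. It is semisimple, by the theorems of Dieudonn\'e--Manin and Maschke, and its $\Hom$ groups are finite-dimensional over $\Qp$. A product $\prod_\Delta$ will always run over the isomorphism classes of simple objects of $\cS$.

\begin{lemma}\label{isotypic}
Let $H$ be the limit of a countable inverse system in $\cS$, regarded as a Fr\'echet space. Then $H$ is a countable product of simple objects, and evaluation induces a canonical isomorphism
$$\prod_\Delta\;\uHom_{\varphi,I_K}(\Delta,H)\sol_{\End(\Delta)}\Delta\;\cong\;H.$$
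\end{lemma}
\begin{proof}
Passing to the stable images, we may assume that the transition maps are surjective. They split, so $H=\prod_{j\in J}D_j$ with $J$ countable and $D_j$ simple. For $\Delta$ simple, let $J_\Delta$ be the set of $j$ such that $D_j\cong\Delta$. Then $\uHom_{\varphi,I_K}(\Delta,H)\cong\Qp^{J_\Delta}\otimes\End(\Delta)$. By (F2), evaluation identifies the factor indexed by $\Delta$ with $\prod_{j\in J_\Delta}D_j\subset H$. The sum of these inclusions extends uniquely by continuity to the product, and the extension is an isomorphism.
\end{proof}

\subsection{Definition of the functor}
Let $B_{\log}=B[U]$, where $U=\log[p^\flat]$. We have $\varphi(U)=pU$, $N=-d/dU$, and $g(U)-U\in\Zz_pt$ for $g\in\GK$. Put $P:=B_{\log}[1/t]$. For each finite extension $L/\Fb$, the map $P\otimes_{\Fb}L\to B_{\dR}$ is injective, \cite[\S10.3]{FF}. Consequently,
\begin{equation}\label{invariants}
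P^{I}=\Fb\qquad\text{for every open subgroup }I\subset I_K.
\end{equation}
The ring $P$ is the union of the finite free $B$-modules $P_n:=\bigoplus_{0\le r\le n}B\,t^{-n}U^r$, which are stable under $\varphi$, $N$ and $\GK$. Let $\Pp_n:=P_n\otimes_B\Bb$ be the corresponding sheaves on $C_v$. For $\Delta\in\cS$, with dual $\Delta^*$, consider the complex in degrees $0$ and $1$
$$V_n(\Delta):=[\Delta^*\otimes_{\Fb}\Pp_n\xrightarrow{\varphi-1}\Delta^*\otimes_{\Fb}\Pp_n].$$
The elements $t^{-n}U^r$ are eigenvectors of $\varphi$, so $V_n(\Delta)$ is reflexive by Lemma \ref{refl}.

\begin{df}\label{defst}
For $M\in D(K_v)$, $i\in\Zz$ and $\Delta\in\cS$, we put
$$h^i_M(\Delta):=\Bigl(\colim_nH^i\bigl(\Spa C,\;M|_C\eps V_n(\Delta)\bigr)\Bigr)^{I_K}.$$
Here the invariants are the intersection of the kernels of $g-1$, for $g\in I_K$. We define
$$\bD^i_{\st}(M):=\prod_\Delta\;h^i_M(\Delta)\sol_{\End(\Delta)}\Delta.$$
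\end{df}

The Frobenius acts through the second factors. To define the other operators, let $\Delta'$ be $\Delta$ with Frobenius $p^{-1}\varphi$. For $g\in\GK$, let $\Delta^g$ be $\Delta$ with its $\Fb$-structure and its $I_K$-action transported by $g$. The actions of $N$ and $g$ on $\Pp_n$ induce maps
$$N:h^i_M(\Delta)\to h^i_M(\Delta'),\qquad g:h^i_M(\Delta)\to h^i_M(\Delta^g),$$
where for the second one we use that $M$ is defined over $K$. The operations $\Delta\mapsto\Delta'$ and $\Delta\mapsto\Delta^g$ permute the simple objects and preserve the underlying groups. We let $N$ and $g$ act on $\bD^i_{\st}(M)$ by $u\otimes x\mapsto Nu\otimes x$ and $u\otimes x\mapsto gu\otimes x$.

\subsection{The comparison with the Hyodo--Kato cohomology}\label{proofB}
Let $X$ be as in Theorem \ref{B}, and write $H^i:=H^i_{\HK}(X_C)$, with coefficients in $\Fb$. We rely on the following two results.

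\begin{theorem}[{Colmez--Nizio{\l}, \cite[\S4]{CN1}, \cite{CN2}}]\label{structure}
The space $H^i$ is the limit of a countable inverse system of finite-dimensional $(\varphi,N,\GK)$-modules over $\Fb$. Each of them has Frobenius slopes in $[0,i]$, and $I_K$ acts on it through a finite quotient.
\end{theorem}

In particular, $N^{i+1}=0$ on $H^i$.

\begin{theorem}[{Bosco, \cite[Theorem 1.4(i)]{Bo2}}]\label{bosco2}
Let $\alpha$ be the projection from the $v$-site to the \'etale site of $X_C$, and put $R\Gamma_B(X_C):=R\Gamma(X_C,L\eta_tR\alpha_*\Bb)$. There is a natural isomorphism of complexes of solid $B$-modules, compatible with $\varphi$ and $\GK$,
$$R\Gamma_B(X_C)\simeq\bigl(R\Gamma_{\HK}(X_C)\sol_{\Fb}B_{\log}\bigr)^{N=0}.$$
Here the tensor product and the kernel of $N$ are derived.\footnote{The result is stated for connected varieties over $C$. We apply it to the finitely many connected components of $X_C$.}
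\end{theorem}

\begin{cor}\label{period}
There is a natural isomorphism, compatible with $\varphi$, $N$ and $\GK$,
$$H^i(X_C,\Bb)\otimes_BP\cong H^i\sol_{\Fb}P.$$
On the left, $N$ acts through $P$. On the right, it acts by the Leibniz rule.
\end{cor}
\begin{proof}
The complex $R\alpha_*\Bb$ sits in non-negative degrees, and $\alpha_*\Bb$ has no $t$-torsion. Hence there is a natural map $L\eta_tR\alpha_*\Bb\to R\alpha_*\Bb$, whose kernel and cokernel on the $j$-th cohomology sheaves are killed by $t^j$, \cite[\S6]{BMS}. By the hypercohomology spectral sequence, each cohomology group of its cone is killed by a power of $t$. Thus $H^i_B(X_C)[1/t]\cong H^i(X_C,\Bb)[1/t]$.

By (F2), the $i$-th cohomology group of $R\Gamma_{\HK}(X_C)\sol_{\Fb}B_{\log}$ is $H^i\sol_{\Fb}B_{\log}$. As $N$ is nilpotent on $H^i$, the automorphism $\exp(N\otimes U)$ of this module is well defined. It conjugates $1\otimes N$ into the total monodromy operator. The latter is therefore surjective, and its kernel $E^i$ satisfies $E^i\otimes_BB_{\log}\cong H^i\sol_{\Fb}B_{\log}$. Theorem \ref{bosco2} now gives $H^i_B(X_C)\cong E^i$, and it remains to invert $t$.
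\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $M=\Hh(X,\Qp)$, and fix $\Delta\in\cS$. By Proposition \ref{proj}, we have
$$H^i(\Spa C,\;M|_C\eps V_n(\Delta))=H^i(X_C,V_n(\Delta)).$$
Since $P_n$ is finite free over $B$, we also have $H^i(X_C,\Pp_n)=H^i(X_C,\Bb)\otimes_BP_n$. Set $Q^i:=(\Delta^*\otimes_{\Fb}H^i)\sol_{\Fb}P$. Passing to the colimit over $n$ and using Corollary \ref{period}, we obtain an exact sequence
\begin{equation}\label{les}
Q^{i-1}\xrightarrow{\varphi-1}Q^{i-1}\longrightarrow\colim_nH^i(X_C,V_n(\Delta))\longrightarrow Q^i\xrightarrow{\varphi-1}Q^i.
\end{equation}

By Theorem \ref{structure} and Lemma \ref{isotypic}, we can write $\Delta^*\otimes H^i=\prod_jD_j$. This is a countable product of objects of $\cS$, whose slopes are bounded above by a constant $c$. By (F2), $Q^i$ is the increasing union
\begin{equation}\label{union}
Q^i=\bigcup_n\;\prod_j(D_j\otimes_{\Fb}P_n).
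\end{equation}

We first show that $\varphi-1$ is surjective on $Q^i$, for every $i$. Fix $r\ge0$. On $D_j\otimes B\,t^{-n}U^r$, this operator corresponds to $p^{r-n}\varphi-1$ on $D_j\otimes B$. Its cokernel is the $H^1$ of a vector bundle on $\mathrm{FF}_C$ whose slopes are at least $n-r-c$. Hence it vanishes for $n\ge r+c$, \cite[\S8.2]{FF}, and this bound does not depend on $j$. By (F1), the operator is then surjective as a map of solid vector spaces. Products and filtered colimits of solid vector spaces are exact. So $\varphi-1$ is surjective on the summand of $Q^i$ of degree $r$ in $U$, and therefore on $Q^i$. By (\ref{les}), we conclude that
$$h^i_M(\Delta)=(Q^i)^{\varphi=1,\,I_K}.$$

Next, we compute the inertia invariants. Some open normal subgroup of $I_K$ acts trivially on $D_j$, so (\ref{invariants}) gives $(D_j\otimes P_n)^{I_K}=D_j^{I_K}$. Invariants commute with products and with increasing unions. Hence (\ref{union}) shows that $(Q^i)^{I_K}=(\Delta^*\otimes H^i)^{I_K}$, and
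$$h^i_M(\Delta)=\uHom_{\varphi,I_K}(\Delta,H^i).$$
This identification is natural in $\Delta$ and in $X$. By Corollary \ref{period}, it carries the maps $N$ and $g$ on $h^i_M$ to composition with the operators $N$ and $g$ of $H^i$. Lemma \ref{isotypic} now yields $\bD^i_{\st}(M)\cong H^i$. This isomorphism commutes with $\varphi$, $N$ and $\GK$ on each factor, hence everywhere by continuity.
\end{proof}

\subsection{An obstruction on the level of complexes}
In the next statement, $(\varphi,N,\GK)$-modules are taken over $\Fb$. They may have any dimension, and they satisfy the usual relation $N\varphi=p\varphi N$. There is no conflict with \cite{CGLN}, whose period ring does not satisfy this relation.

\begin{prop}\label{nogo}
There is no $\Qp$-linear triangulated functor $\Phi$ from $D(K_v)$ to the derived category of $(\varphi,N,\GK)$-modules whose restriction to de Rham representations is isomorphic to $D_{\mathrm{pst}}$.
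\end{prop}
\begin{proof}
Suppose that $\Phi$ exists. Let $\kappa:K^\times\to H^1(\GK,\Qp(1))$ be the Kummer map, and let $\psi\in H^1(\GK,\Qp)$ be a non-zero unramified class. By local class field theory, $\kappa(1+p)\cup\log\chi$ and $\kappa(p)\cup\psi$ both generate the line $\Ext^2(\Qp,\Qp(1))$. The extension $\kappa(1+p)$ is crystalline, so the slope decomposition splits its $D_{\mathrm{pst}}$. Thus $\Phi(\kappa(1+p))=0$, and $\Phi$ kills this line.

It follows that the Yoneda product of $D_{\mathrm{pst}}(\kappa(p))$ and $D_{\mathrm{pst}}(\psi)$ vanishes. So there is a module $D$ of dimension $3$, containing $D_{\mathrm{pst}}(\kappa(p))$, whose quotient by $D_{\mathrm{pst}}(\Qp(1))$ is $D_{\mathrm{pst}}(\psi)$. The representation $D^{\varphi=1}$ of $\GK$ is the non-split extension $\psi$, while $D^{\varphi=1/p}$ is the trivial line. The equivariant map $N:D^{\varphi=1}\to D^{\varphi=1/p}$ is non-zero on the invariant line, because $N\ne0$ on $D_{\mathrm{pst}}(\kappa(p))$. It therefore splits $\psi$, which is a contradiction.
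\end{proof}

\section{\textbf{An application}}\label{appli}

It remains to prove Theorem \ref{C}. Let $X$ be a smooth rigid-analytic variety over $K$, and put $M=\Hh(X,\Qp)$. We have $H^0(X_v,\Oh)=\cO(X)$, \cite[Corollary 6.19]{Sch1}. Hence Proposition \ref{proj} and Theorem \ref{ALB}(i) give an isomorphism of condensed $K$-vector spaces
\begin{equation}\label{functions}
\cO(X)\cong H^1R\uHom_{K_v}(\Oh,M(1)),\qquad a\mapsto[a].
\end{equation}
The class $[a]$ is adjoint to $\delta_0\circ a:\Oh\to\Qp(1)[1]$ on $X_v$. In particular, $[1]$ is the composite of $\delta_0$ with the unit of $M$. Let $\mu:\Oh\otimes\Oh\to\Oh$ be the multiplication.

\begin{lemma}\label{product}
Let $a,b,c\in\cO(X)$. Then $c=ab$ if and only if the morphism
$$[a]\cup[b]-[1]\cup[c]:\;\Oh\otimes\Oh\to M(2)[2]$$
factors through $\mu$.
\end{lemma}
\begin{proof}
By adjunction, we can work on $X_v$ and replace $M$ by $\Qp$. Applying Theorem \ref{ALB}(i) in the second variable, we get
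$$\Hom(\Oh\otimes\Oh,\Qp(2)[2])=\Ext^1_{X_v}(\Oh,\Oh(1)),\qquad\Hom(\Oh,\Qp(2)[2])=H^1(X_v,\Oh(1)).$$
The isomorphism of Theorem \ref{ALB}(i) is $\Oh$-linear. Hence composition with $\mu$ corresponds to the map induced by the action $\Oh\to R\sHom(\Oh,\Oh)$. Since $\sHom(\Oh,\Oh)=\Oh$, the local-to-global spectral sequence shows that the image of this map is the kernel of
$$\Ext^1_{X_v}(\Oh,\Oh(1))\longrightarrow H^0(X_v,\sExt^1(\Oh,\Oh(1)))=\cO(X)\cdot e.$$

Up to a sign independent of $a$ and $b$, the class $[a]\cup[b]$ corresponds to the composite
$$\Oh\xrightarrow{\delta_0\circ a}\Qp(1)[1]\xrightarrow{\;b\;}\Oh(1)[1],$$
which is $b\circ e\circ a$. Locally on $X_v$, the function $a$ lifts to $\Bb_{\dR}^+/\Fil^2$. Multiplication by a lift is an endomorphism of the extension $e$, so $e\circ a=a\circ e$ locally. The class in the statement therefore maps to $\pm(ab-c)\,e$, and we conclude by Theorem \ref{ALB}(ii).
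\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By (\ref{functions}), the given isomorphism induces an isomorphism of $K$-Fr\'echet spaces $\cO(X')\cong\cO(X)$. It preserves $1$, and it is multiplicative by Lemma \ref{product}.

It suffices to check that a continuous homomorphism of $K$-algebras $\cO(X')\to\cO(X)$ comes from a unique morphism $X\to X'$. Write $X'$ as an increasing admissible union of affinoids $X'_n$ such that $\cO(X')$ has dense image in each $\cO(X'_n)$. Let $Y\subset X$ be an open affinoid. The map $\cO(X')\to\cO(Y)$ is bounded for the seminorm of some $X'_n$, so it extends uniquely to $\cO(X'_n)$. This gives a morphism $Y\to X'$. By density, it is the only morphism inducing the given map on functions. These morphisms therefore glue to the required one.
\end{proof}

\end{document}
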